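\documentclass{amsart}
\usepackage{amssymb}
\def\AA{{\mathcal A}}
\def\KK{{\mathcal K}}
\def\OO{{\mathcal O}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\CP{{\mathbb{C}P}}
\def\Fix{\operatorname{Fix}}
\def\Spec{\operatorname{Spec}}
\def\ind{\operatorname{ind}}
\def\bt{\beta_{\rm tot}}
\def\n{\noindent}

\begin{document}

\title[Growth of periodic orbits]{Loop rotation, Floer barcodes, and the growth of periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53D40, 37J12, 37C25}
\keywords{Hofer--Zehnder conjecture, Conley conjecture, boundary depth, Smith inequality, loop rotation, mean index}

\begin{abstract}
The Hofer--Zehnder and Conley conjectures assert that large classes of Hamiltonian diffeomorphisms have infinitely many periodic orbits. In dimension greater than two, the known proofs give a bounded number of orbits for each large prime period. We prove lower bounds that are linear in the period, as for a twist map.

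Let $M$ be a closed monotone symplectic manifold with semisimple quantum homology, such as $\CP^n$. We show that a Hamiltonian diffeomorphism with more fixed points than the total Betti number of $M$ has at least $cp$ simple $p$-periodic {\it orbits} for every large prime $p$. Fixed points and orbits are counted with their Floer multiplicities. In particular, a strongly nondegenerate Hamiltonian diffeomorphism of $\CP^n$ has either exactly $n+1$ periodic points or at least $cT^2/\log T$ orbits of period at most $T$ for all large $T$. The proof rests on a Smith-type inequality which counts orbits instead of points.

Under an explicit open and dense condition on the fixed points, we also obtain linear bounds without multiplicities and for composite periods, both on $\CP^n$ and on all symplectic Calabi--Yau manifolds, rational or not.
\end{abstract}

\maketitle

\centerline{\bf Contents}\medskip
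\n\S1. Introduction and the main results\par
\n\S2. Preliminaries and review of barcodes\par
\n\S3. The mapping cone and its deformations\par
\n\S4. Degenerate Hamiltonians and rounding of the action\par
\n\S5. Proof of the Smith inequality for orbits\par
\n\S6. The trace of the loop rotation\par
\n\S7. Applications to the growth of periodic orbits

\section*{\bf \S 1. Introduction and the main results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $\phi$ be the time-one map of a Hamiltonian $H:S^1\times M\to\R$. The capped one-periodic orbits of $H$ are the critical points of the action functional
$$
\AA_H([z,w])=-\int w^*\omega-\int_0^1H(t,z(t))\,dt .
$$
Oh \cite{Oh} proved that, for nondegenerate $H$ on a strongly semi-positive manifold, each spectral invariant $\rho(H;a)$ is the level of a Floer cycle, and hence the action of an orbit. On the way he showed that every Floer boundary has a primitive whose level is higher by a bounded amount \cite[Proposition 8.8]{Oh}. Usher \cite{U1} proved both statements algebraically and in general. The optimal constant in the second one is the {\it boundary depth} $\beta(\phi)$ \cite{U2}, the length of the longest finite bar in the Floer barcode \cite{PS,UZ}. The question of this paper is {\it how many periodic orbits this chain level structure forces}.

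There are two main existence theorems.
\begin{itemize}
\item[(1)] {\bf (Conley conjecture)} If $c_1$ vanishes on $\pi_2(M)$, every Hamiltonian diffeomorphism has infinitely many periodic orbits \cite{SZ,Hi,Gi,GG1,He}.
\item[(2)] {\bf (Hofer--Zehnder conjecture)} If $M$ is monotone with semisimple quantum homology, the same holds for every Hamiltonian diffeomorphism with more fixed points, counted homologically, than the total Betti number of $M$. This is Shelukhin's theorem \cite{Sh}. It generalizes the theorem of Franks \cite{Fr} on $S^2$ and addresses a question in \cite[p.~263]{HZ}. See \cite{Al,CGG,AL,BX,BSWX} for other proofs, extensions and related results.
\end{itemize}

Denote by $P(T)$ the number of periodic orbits of $\phi$ of period at most $T$. To our knowledge, in dimension greater than two these results give at best a bounded number of new orbits for each large prime, and so $P(T)\gtrsim T/\log T$. A twist map, on the other hand, has an orbit for each rotation number $j/p$ in an interval. It thus has at least $cp$ orbits of period $p$, and $P(T)\gtrsim T^2$. Whether growth of this kind holds in the settings (1) and (2) is asked in the problem list \cite{A+}.

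We write $\Fix(\phi^k)$ for the set of fixed points of $\phi^k$ whose Hamiltonian loops are contractible. The {\it multiplicity} of an isolated point $x\in\Fix(\phi^k)$ over a field $\K$ is the dimension of its local Floer homology,
$$
m(\phi^k,x;\K)=\dim_\K HF^{loc}(\phi^k,x;\K).
$$
It equals $1$ when $x$ is nondegenerate, and it is constant along the orbits of $\phi$. Put
$$
N(\phi;\K)=\sum_{x\in\Fix(\phi)}m(\phi,x;\K).
$$
For a prime $p$, let $\OO(\phi,p)$ be the sum of $m(\phi^p,x;\F_p)$ with {\it one point $x$ taken from each orbit} of $\phi$ in $\Fix(\phi^p)$. Let $\OO^*(\phi,p)$ be the same sum over the {\it simple} orbits, i.e., those with $p$ elements. A sum over infinitely many orbits is set equal to $\infty$.
\medskip

{\n\bf Theorem I (Linear growth in the Hofer--Zehnder conjecture).} {\it Let $(M,\omega)$ be closed and monotone, with semisimple even quantum homology over $\Q$. Suppose that $\Fix(\phi)$ is finite and
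$$
N(\phi;\Q)>\dim H_*(M;\Q).
$$
Then there is $c>0$ such that
$$
\OO^*(\phi,p)\geq c\,p
$$
for all sufficiently large primes $p$.}
\medskip

The theorem applies to projective spaces, complex Grassmannians and their monotone products. It is a consequence of the following inequality, in which semisimplicity plays no role.

Let $\bt(\phi)$ be the total length of the finite bars of $\phi$. Only finitely many free homotopy classes contain one-periodic orbits of $H$. We denote by $Q=Q(H)$ twice the product of the orders of those which have finite order in $\pi_1(M)$. Thus $Q=2$ when $\pi_1(M)$ is torsion free.
\medskip

{\n\bf Theorem II (Smith inequality for orbits).} {\it Let $(M,\omega)$ be closed and monotone, and let $p\nmid Q$ be a prime such that $\Fix(\phi^p)$ is finite. Then, with coefficients in $\F_p$,}
$$
p\,\bt(\phi)\ \leq\ \beta(\phi^p)\,\big(\OO(\phi,p)-\dim H_*(M)\big).\leqno(1.1)
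$$

This should be compared with Shelukhin's inequality $p\,\bt(\phi)\leq\bt(\phi^p)$, which gives
$$
p\,\bt(\phi)\leq\tfrac12\,\beta(\phi^p)\,\big(N(\phi^p)-\dim H_*(M)\big).\leqno(1.2)
$$
A simple orbit is counted $p$ times in (1.2) and once in (1.1). The resulting linear rate cannot be improved in (1.1), in any dimension (Remark 5.1).

Our next two theorems count orbits without multiplicities and allow composite periods. They require a condition on the fixed points. Let $\Delta_k(x)$ be the mean index \cite{SZ} of $x\in\Fix(\phi^k)$. It does not depend on the capping when $c_1|_{\pi_2(M)}=0$. On $\CP^n$, with lines of area $1$, we use instead the augmented action of \cite{GG1},
$$
\widetilde\AA_k(x)=\AA_{H^{\natural k}}(x)-\frac{\Delta_k(x)}{2(n+1)},
$$
which does not depend on the capping either. Here $H^{\natural k}(t,x)=kH(kt,x)$.

Let $f$ be $\Delta_1$ or $\widetilde\AA_1$. A bounded open interval $I$ is a {\it gap of $f$} if it contains no value of $f$ on $\Fix(\phi)$. We then denote by $\chi(I)$ the total fixed point index of the compact set $\{x\in\Fix(\phi)\mid f(x)\geq\sup I\}$.
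\medskip

{\n\bf Theorem III (Calabi--Yau manifolds).} {\it Let $(M,\omega)$ be closed with $c_1|_{\pi_2(M)}=0$. Suppose that $\Delta_1$ has a gap $I\subset(0,\infty)$ with $\chi(I)\neq0$. Let $k$ be prime to $Q$. Then for each integer $j$ with $[j-n,j+n]\subset kI$, there is $x\in\Fix(\phi^k)$ with $\Delta_k(x)\in[j-n,j+n]$.}
\medskip

{\n\bf Theorem IV (Projective spaces).} {\it Let $M=\CP^n$. Suppose that $\widetilde\AA_1$ has a gap $I$ with $\chi(I)\neq0,\,n+1$. Let $k$ be odd. Then every closed interval of length $2$ in $kI$ contains $\widetilde\AA_k(x)$ for some $x\in\Fix(\phi^k)$.}
\medskip

We derive the following growth estimates. Recall that $\phi$ is {\it strongly nondegenerate} if all its iterates are nondegenerate.
\medskip

{\n\bf Theorem V (Growth).} {\it
\begin{itemize}
\item[(1)] Let $M$ be as in Theorem I and let $\phi$ be strongly nondegenerate. Then either $\phi$ has exactly $\dim H_*(M;\Q)$ contractible periodic points, or
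$$
\liminf_{T\to\infty}\frac{P(T)\log T}{T^2}>0.\leqno(1.3)
$$
\item[(2)] Under the hypotheses of Theorem III or of Theorem IV, $\phi$ has at least $cp$ distinct simple $p$-periodic orbits for all large primes $p$. Moreover $(1.3)$ holds, and
$$
\limsup_{T\to\infty}\frac{P(T)}{T^2}>0.\leqno(1.4)
$$
\item[(3)] In each of these two theorems, the Hamiltonians satisfying the hypothesis form a $C^2$-open and $C^\infty$-dense set.
\end{itemize}}

These results do not settle the question of \cite{A+} completely. We do not know how to remove the logarithm from (1.3), the multiplicities from Theorem I, or the hypothesis $\chi(I)\neq 0$ from Theorem III.

The proofs use the loop rotation operator $\tau$ on the Floer complex of $\phi^k$ \cite{PS}. For Theorem II we rely on the equivariant localization theorem of Seidel \cite{Se}, Shelukhin--Zhao \cite{ShZ} and Shelukhin \cite{Sh}. The idea of viewing the Tate complex as a deformation of the mapping cone of $1-\tau$ is Shelukhin's. He goes on to compare the total bar length of this cone with that of $\phi^p$.

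Our point of departure is that {\it the cone itself is a small complex}. Its bars are at most twice as long as the longest bar of $\phi^p$, while their number is controlled by the number of orbits, not of points. A long bar in the Tate complex must therefore be paid for by many different orbits.

For Theorems III and IV we apply the Hopf trace formula to $\tau$ on a part of the Floer complex. This is a Floer-theoretic relative of Dold's congruences \cite{Do}. The use of the mean index and the augmented action to separate orbits goes back to \cite{SZ} and \cite{GG1}.

The paper is arranged as follows. Section 2 states the known results that we use. Section 3 contains the algebraic estimate, and section 4 the device that extends it to degenerate Hamiltonians. We prove Theorems I and II in section 5, Theorems III and IV in section 6, and Theorem V in section 7.
\bigskip

\n{\bf Notations}
\begin{itemize}
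\item[(1)] $\Lambda_\K=\{\sum a_iT^{\lambda_i}\mid a_i\in\K,\ \lambda_i\to+\infty\}$ is the Novikov field, and $\Lambda^0_\K$ is its valuation ring, where all $\lambda_i\geq0$. (In sections 2--6 the letter $T$ denotes only this variable.)
\item[(2)] A subscript $0$ on a complex or a chain map denotes its reduction modulo the maximal ideal of $\Lambda_\K^0$.
\item[(3)] $\Spec(H)$ is the set of critical values of $\AA_H$.
\item[(4)] $\mu$ is the Conley--Zehnder index, normalized so that the fundamental class has degree $n$. Attaching a sphere $A$ to a capping lowers $\AA_H$ by $\omega(A)$ and $\mu$ by $2c_1(A)$.
\item[(5)] $\ind(\phi,x)$ is the fixed point index.
\end{itemize}

\section*{\bf \S 2. Preliminaries and review of barcodes}

\subsection*{\it 2.1. Complexes over the valuation ring}

By a {\it complex} we mean a $\Z/2$-graded free $\Lambda^0_\K$-module $C$ of finite rank with a differential $\partial$. Put $b(C)=\dim H(C\otimes\Lambda_\K)$. Then $\partial$ has rank $r=(\operatorname{rank}C-b(C))/2$. The nonzero entries of its Smith normal form are $T^{\beta_1},\dots,T^{\beta_r}$ with $\beta_1\geq\dots\geq\beta_r\geq0$. We set $\beta_i=0$ for $i>r$, and
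$$
\beta(C)=\beta_1,\qquad\bt(C)=\sum_i\beta_i .
$$

{\n\bf Lemma 2.1.} {\it
\begin{itemize}
\item[(1)] $H(C)\cong(\Lambda^0_\K)^{b(C)}\oplus\bigoplus_i\Lambda^0_\K/T^{\beta_i}\Lambda^0_\K$.
\item[(2)] $\bt(C)$ is the least valuation of an $r\times r$ minor of $\partial$.
\item[(3)] $\dim_\K H(C_0)=b(C)+2\,\#\{i\mid\beta_i>0\}$.
\item[(4)] Multiply each vector of a basis of $C$ by a power $T^\epsilon$ with $|\epsilon|\leq\delta$, and suppose that $\partial$ preserves the $\Lambda^0_\K$-span $C'$ of the new basis. Then $|\beta_i(C')-\beta_i(C)|\leq2\delta$ for all $i$.
\end{itemize}}

\begin{proof}
The first three statements can be read off from the normal form. In (4), the new matrix is $\partial'=U^{-1}\partial U$, where $T^\delta U$ and $T^\delta U^{-1}$ are invertible over $\Lambda_\K$ and have entries in $\Lambda^0_\K$. Multiplication by such a matrix does not decrease any of the exponents. Since $T^{2\delta}\partial'=(T^\delta U^{-1})\,\partial\,(T^\delta U)$, we get $\beta_i(C')+2\delta\geq\beta_i(C)$. The other inequality follows by symmetry.
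\end{proof}

\subsection*{\it 2.2. The Floer complex and the loop rotation}

Assume that $M$ is monotone or that $c_1|_{\pi_2(M)}=0$, so that the classical construction \cite{HS} applies. For nondegenerate $H$, the complex $CF(H)$ is freely generated over $\Lambda^0_\K$ by $\Fix(\phi)$, and each Floer trajectory of energy $E$ is counted with the weight $\pm T^E$. We have $b(CF(H))=\dim H_*(M;\K)$.

The numbers $\beta_i(\phi)=\beta_i(CF(H))$ are the lengths of the finite bars of $\phi$. They are Lipschitz in Hofer's metric \cite{UZ}, and so extend continuously to all $\phi$. This defines $\beta(\phi)=\beta_1(\phi)$ and $\bt(\phi)=\sum\beta_i(\phi)$.

Now suppose that $\phi^k$ is nondegenerate, which can be arranged by a $C^\infty$-small perturbation of $H$. The rotation $z(t)\mapsto z(t+1/k)$ preserves $\AA_{H^{\natural k}}$ and $\mu$. It identifies the Floer complex of $(H^{\natural k},J)$ with that of $H^{\natural k}$ and the rotated almost complex structure. Composing with the continuation map back to $J$, we obtain the {\it loop rotation}
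$$
\tau:CF(H^{\natural k})\to CF(H^{\natural k}).
$$
It is a chain map of degree zero. The Hamiltonian is not changed in the continuation, so the only solutions of zero energy are the stationary ones. Therefore
$$
\tau_0(x)=\pm\phi(x)\quad\text{for }x\in\Fix(\phi^k),\qquad\tau_0^k=1.\leqno(2.1)
$$
The almost complex structures entering $\partial$ and $\tau$ can be chosen arbitrarily close to a fixed one.

We call a linear operator on $CF(H^{\natural k})$ {\it filtered} if each matrix entry is a sum of terms $cT^E$, where $E\geq0$ is the difference between the actions of some cappings of the input and the output. Both $\partial$ and $\tau$ are filtered. The same term will be used for an operator on a direct sum of copies of $CF(H^{\natural k})$.

\subsection*{\it 2.3. Three known theorems}

Let $\KK=\F_p((u))$. The first theorem summarizes the construction of the $\Z/p$-equivariant Tate complex and the equivariant pair-of-pants isomorphism. It is due to Seidel \cite{Se} for $p=2$ and to Shelukhin--Zhao \cite{ShZ} for odd $p$ in the exact and aspherical settings. We use the monotone version over the valuation ring, established in \cite{Sh} in the proof of Theorem D there.
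\medskip

{\n\bf Theorem 2.2 \cite{Se,ShZ,Sh}.} {\it Let $M$ be monotone, let $p\nmid Q$ be a prime, and let $\phi^p$ be nondegenerate. Put $C=CF(H^{\natural p})$, with coefficients in $\F_p$. There are filtered operators $d^{(0)},d^{(1)},\dots$ on $C\oplus C$ with the following properties.
\begin{itemize}
\item[(1)] $d^{(0)}$ is the differential of the mapping cone of $1-\tau$.
\item[(2)] $\widehat d=\sum_{i\geq0}u^id^{(i)}$ is a differential on $\widehat D=(C\oplus C)\otimes\Lambda^0_\KK$.
\item[(3)] $b(\widehat D)=2\dim H_*(M;\F_p)$, and $\beta_{2i-1}(\widehat D)=\beta_{2i}(\widehat D)=p\,\beta_i(\phi)$ for all $i$.
\end{itemize}}

The exponents of $T$ that occur here lie in a discrete subset of $[0,\infty)$, so the entries of $\widehat d$ do belong to $\Lambda^0_\KK$.

The second theorem is Theorem B of \cite{Sh}, in the form uniform in the characteristic that is used there to prove Theorem A.
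\medskip

{\n\bf Theorem 2.3 \cite{Sh}.} {\it Let $M$ be as in Theorem I. There is $B>0$ such that, for all sufficiently large primes $p$, we have $\beta(\psi)\leq B$ over $\F_p$ for every Hamiltonian diffeomorphism $\psi$ of $M$.}
\medskip

On $\CP^n$ with lines of area $1$, the spectral norm is at most $n/(n+1)$ and bounds the boundary depth \cite{EP,KS}. Thus, over any field,
$$
\beta(\psi)\leq\frac n{n+1}.\leqno(2.2)
$$

{\n\bf Theorem 2.4 \cite{GG2}.} {\it Let $x$ be an isolated fixed point of $\phi$. Suppose that no eigenvalue of $d\phi(x)$ other than $1$ is a $k$-th root of unity. Then $x$ is an isolated fixed point of $\phi^k$, and $m(\phi^k,x;\K)=m(\phi,x;\K)$.}

\section*{\bf \S 3. The mapping cone and its deformations}

In this section $C$ is a complex over $\Lambda^0_\K$ and $S:C\to C$ is a chain map. We denote by $(D,d^{(0)})$ the mapping cone of $S$. A {\it deformation} of $D$ is a complex $\widehat D=D\otimes\Lambda^0_{\K((u))}$ whose differential has the form
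$$
\widehat d=d^{(0)}+ud^{(1)}+u^2d^{(2)}+\cdots,
$$
where the $d^{(i)}$ are defined over $\Lambda^0_\K$.
\medskip

{\n\bf Proposition 3.1.} {\it Let $\widehat D$ be a deformation of $D$ with $b(\widehat D)=2b(C)$. Let $\kappa$ be the dimension of the kernel of the map induced by $S_0$ on $H(C_0)$. Then $\kappa\geq b(C)$, and}
$$
\bt(\widehat D)\leq2\,\beta(C)\,\big(\kappa-b(C)\big).
$$

\begin{proof}
The proof has three steps. The first is the deformation argument of \cite{Sh}.
\smallskip

\n{\it Step 1: Comparison of $\widehat D$ with $D$.}
A minor of $\widehat d$ is a power series in $u$ whose constant term is the corresponding minor of $d^{(0)}$. Its $T$-adic valuation is the least valuation of its coefficients, so it is at most that of the constant term. In particular $\widehat d$ has rank at least that of $d^{(0)}$, and
$$
2b(C)=b(\widehat D)\leq b(D).
$$
On the other hand, the exact sequence of the cone shows that $b(D)$ is twice the dimension of the kernel of $S_*$ on $H(C\otimes\Lambda_\K)$. Hence $b(D)\leq2b(C)$. We conclude that
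$$
b(D)=2b(C),\qquad S_*=0\ \text{ on }H(C\otimes\Lambda_\K).\leqno(3.1)
$$
The two differentials therefore have the same rank. Comparing the minors of that size, we obtain from Lemma 2.1 (2)
$$
\bt(\widehat D)\leq\bt(D).\leqno(3.2)
$$

\n{\it Step 2: The length of the bars of $D$.}
Write $\beta=\beta(C)$, and let $\mathrm{Tor}$ be the torsion submodule of $H(C)$. It is annihilated by $T^\beta$. Consider the exact sequence
$$
0\to H(C)/S_*H(C)\to H(D)\to\ker\big(S_*|_{H(C)}\big)\to0 .
$$
By (3.1) we have $S_*H(C)\subset\mathrm{Tor}$. So the torsion submodule of the left term is $\mathrm{Tor}/S_*H(C)$, which is annihilated by $T^\beta$.

Let $y\in H(D)$ be a torsion element. Its image in the right term lies in $\mathrm{Tor}$. Hence $T^\beta y$ is a torsion element of the left term, and $T^{2\beta}y=0$. By Lemma 2.1 (1),
$$
\beta(D)\leq2\beta(C).\leqno(3.3)
$$

\n{\it Step 3: The number of the bars of $D$.}
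The complex $D_0$ is the cone of $S_0$, so $\dim H(D_0)=2\kappa$. By Lemma 2.1 (3) and (3.1), exactly $\kappa-b(C)$ of the numbers $\beta_i(D)$ are positive. Together with (3.2) and (3.3), this proves the proposition.
\end{proof}

When $\phi^p$ is nondegenerate, Theorem II already follows. Indeed, take $S=1-\tau$. By (2.1), $\kappa$ is at most the number of orbits of $\phi$ in $\Fix(\phi^p)$, and Theorem 2.2 gives $\bt(\widehat D)=2p\,\bt(\phi)$.

\section*{\bf \S 4. Degenerate Hamiltonians and rounding of the action}

A degenerate orbit may split into an uncontrolled number of orbits under a perturbation, so we cannot simply pass to the limit in (1.1). We first remove the short bars created by the perturbation. In \cite{Sh} a similar difficulty is handled by homological perturbation theory. For our purpose a rescaling of the generators is enough.

Throughout this section $M$ is monotone, and $G$ is a Hamiltonian with finitely many contractible one-periodic orbits. We denote its time-one map by $\psi$. The set $\Spec(G)$ is a finite union of cosets of the discrete group $\omega(\pi_2(M))$. So there is $\sigma=\sigma(G)>0$ such that any two distinct elements of $\Spec(G)$ differ by at least $\sigma$.

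Fix a small number $0<\delta<\sigma/2$, and let $G'$ be nondegenerate and sufficiently $C^\infty$-close to $G$. Each contractible orbit $z'$ of $G'$ is close to a unique orbit $z$ of $G$. The thin cylinder between them identifies the cappings $w'$ of $z'$ with the cappings $w$ of $z$. The number
$$
\epsilon(z')=\AA_{G'}([z',w'])-\AA_G([z,w])
$$
does not depend on the capping, and $|\epsilon(z')|<\delta$. We define the {\it rounded complex} $\overline{CF}(G')$ to be the $\Lambda^0_\K$-span of the vectors $T^{-\epsilon(z')}z'$ in $CF(G')\otimes\Lambda_\K$.
\medskip

{\n\bf Lemma 4.1.} {\it If $\delta$ is small enough and $G'$ is close enough to $G$, then the following hold.
\begin{itemize}
\item[(1)] In the rescaled basis, all exponents of $T$ in the matrix of a filtered operator lie in $\{0\}\cup[\sigma,\infty)$. In particular, such an operator preserves $\overline{CF}(G')$.
\item[(2)] $H\big(\overline{CF}(G')_0\big)=\bigoplus_{x\in\Fix(\psi)}HF^{loc}(\psi,x;\K)$.
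\item[(3)] If $G=H^{\natural p}$ and $G'=(H')^{\natural p}$, then the map induced by $\tau$ on this homology sends the summand of $x$ to the summand of $\phi(x)$.
\end{itemize}}

\begin{proof}
Consider a term $T^E$ in the entry from $z_1'$ to $z_2'$, where
$$
E=\AA_{G'}([z_1',w_1'])-\AA_{G'}([z_2',w_2'])\geq0 .
$$
After rescaling, its exponent is
$$
\overline E=E-\epsilon(z_1')+\epsilon(z_2')=\AA_G([z_1,w_1])-\AA_G([z_2,w_2]).
$$
This is a difference of two elements of $\Spec(G)$, and $\overline E>-2\delta>-\sigma$. Hence $\overline E=0$ or $\overline E\geq\sigma$, which proves (1).

Choose disjoint tubular isolating neighborhoods of the graphs of the orbits of $G$ in $S^1\times M$. We recall the compactness statement underlying local Floer homology \cite{Gi,GG2}. There is $e>0$ such that, for all data close enough to $G$ and a fixed almost complex structure, each Floer or continuation trajectory of energy less than $e$ stays in one of these neighborhoods. Take $2\delta<e$.

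A trajectory with $\overline E=0$ has energy $E<2\delta$, so it stays in one neighborhood. Conversely, a trajectory that stays in one neighborhood has $\overline E=0$, since the neighborhood retracts to the orbit. Thus $\overline{CF}(G')_0$ is the direct sum of the local Floer complexes, which proves (2).

For (3), the rotation carries the generators near $x$ to those near $\phi(x)$. By the same argument, the terms of the continuation map with $\overline E=0$ preserve each summand.
\end{proof}

The following consequence is known \cite{Sh}. We include the proof because it is now immediate.
\medskip

{\n\bf Corollary 4.2.} {\it Over any field $\K$, exactly $\frac12\big(N(\psi;\K)-\dim H_*(M;\K)\big)$ of the numbers $\beta_i(\psi)$ are positive, and each positive one is at least $\sigma(G)$.}

\begin{proof}
By Lemma 4.1 (2) and Lemma 2.1 (3), the rounded complex has this many positive exponents. By Lemma 4.1 (1), its differential is congruent modulo $T^\sigma$ to a matrix over $\K$. So each positive exponent is at least $\sigma$. By Lemma 2.1 (4), these exponents converge to the $\beta_i(\psi)$ as $\delta\to0$ and $G'\to G$.
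\end{proof}

\section*{\bf \S 5. Proof of the Smith inequality for orbits}

\begin{proof}[Proof of Theorem II]
All coefficients are in $\F_p$, and we write $b=\dim H_*(M)$. Fix a small $\delta>0$. Choose $H'$, with time-one map $\phi'$, so that $(\phi')^p$ is nondegenerate and Lemma 4.1 applies to $G=H^{\natural p}$ and $G'=(H')^{\natural p}$. If $H'$ is close to $H$, its one-periodic orbits lie in the free homotopy classes of those of $H$. Hence $p\nmid Q(H')$.

Put $C=\overline{CF}(G')$ and $S=1-\tau$. The operators $d^{(i)}$ of Theorem 2.2 for $H'$ are filtered, so they preserve $C\oplus C$ by Lemma 4.1 (1). They define a deformation $\widehat D$ of the cone of $S:C\to C$. Rescaling the basis does not change the homology over the Novikov field, so $b(\widehat D)=2b=2b(C)$. Thus Proposition 3.1 applies, and it remains to estimate its three terms.

First, by Theorem 2.2 (3) and Lemma 2.1 (4), we have for every $\ell\geq1$
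$$
\bt(\widehat D)\geq2\sum_{i=1}^\ell\big(p\,\beta_i(\phi')-2\delta\big).\leqno(5.1)
$$
Second, again by Lemma 2.1 (4),
$$
\beta(C)\leq\beta\big((\phi')^p\big)+2\delta.\leqno(5.2)
$$
Third, $\kappa$ is the dimension of the space of $\tau$-invariant vectors in
$$
H(C_0)=\bigoplus_{x\in\Fix(\phi^p)}HF^{loc}(\phi^p,x).
$$
By Lemma 4.1 (3), the component of an invariant vector at $\phi(x)$ is determined by its component at $x$. An invariant vector is therefore determined by its components at one point of each orbit, and
$$
\kappa\leq\OO(\phi,p).\leqno(5.3)
$$

Substituting (5.1)--(5.3) into Proposition 3.1, we obtain
$$
\sum_{i=1}^\ell\big(p\,\beta_i(\phi')-2\delta\big)\leq\Big(\beta\big((\phi')^p\big)+2\delta\Big)\big(\OO(\phi,p)-b\big).
$$
With $\ell$ fixed, let $H'\to H$ and $\delta\to0$. Then let $\ell\to\infty$. This gives (1.1).
\end{proof}

\begin{proof}[Proof of Theorem I]
Write $N=N(\phi;\Q)$ and $b=\dim H_*(M;\Q)$, so that $N>b$. All sufficiently large primes $p$ have the following properties.
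\begin{itemize}
\item[(1)] $p\nmid Q$, and the bound of Theorem 2.3 holds over $\F_p$.
\item[(2)] $\dim H_*(M;\F_p)=b$ and $N(\phi;\F_p)=N$. This holds because $H_*(M;\Z)$ and the finitely many integral local Floer homology groups are finitely generated.
\item[(3)] Theorem 2.4 applies with $k=p$ at every point of $\Fix(\phi)$.
\end{itemize}

Fix such a prime. If $\Fix(\phi^p)$ is infinite, then $\OO^*(\phi,p)=\infty$ and there is nothing to prove. Assume that it is finite. Since $p\nmid Q$, the orbits in $\Fix(\phi^p)$ which are not simple are exactly the points of $\Fix(\phi)$. By (2) and (3),
$$
\OO(\phi,p)=N+\OO^*(\phi,p).
$$
By (2) and Corollary 4.2, we have $\bt(\phi)\geq\sigma(H)$ over $\F_p$, and $\sigma(H)$ does not depend on $p$. Theorems II and 2.3 now give
$$
\OO^*(\phi,p)\geq\frac{\sigma(H)}B\,p-(N-b).
$$
Any $c<\sigma(H)/B$ has the required property.
\end{proof}

On $\CP^n$, the bound (2.2) makes the estimate explicit. For all large primes $p$,
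$$
\OO^*(\phi,p)\geq\frac{n+1}n\,\bt(\phi;\F_p)\,p-(N-n-1).
$$

{\n\it Remark 5.1.} The following example shows that (1.1) is sharp up to a constant factor. On $\CP^n$ put $f_j=|z_j|^2/|z|^2$ and
$$
H=g(f_1)+\sum_{j\geq2}\alpha_jf_j,\qquad g''>0,\quad g'(1)-g'(0)>1.
$$
Assume that the numbers $\alpha_0=0,\alpha_2,\dots,\alpha_n,g'(0),g'(1)$ have pairwise irrational differences. At a periodic point, at most one of $z_0,z_2,\dots,z_n$ is nonzero. So $\Fix(\phi^p)$ consists of the $n+1$ coordinate points and of the circles $g'(f_1)-\alpha_j\in\frac1p\Z$ on $n$ coordinate lines.

There are at most $Cp$ such circles. Each is Morse--Bott, with local Floer homology of rank two. Some of them consist of fixed points of $\phi$, so $\bt(\phi)$ is bounded below independently of $p$. For a given $p$, an arbitrarily small perturbation breaks each circle into two orbits. By (2.2), both sides of (1.1) are then of order $p$.

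\section*{\bf \S 6. The trace of the loop rotation}

In this section the coefficient field is $\Q$, and equivariant Floer theory is not used.
\medskip

{\n\bf Lemma 6.1.} {\it Let $k$ be odd and let $\phi^k$ be nondegenerate. Let $X\subset\Fix(\phi^k)$ span a $\tau$-invariant subcomplex of $CF(H^{\natural k})$, or the quotient by such a subcomplex spanned by the remaining generators. If the complex spanned by $X$ is acyclic over $\Lambda_\Q$, then}
$$
\sum_{x\in X,\ \phi(x)=x}\ind(\phi,x)=0 .
$$

\begin{proof}
By the Hopf trace formula, the supertrace of $\tau$ on an acyclic complex vanishes. This supertrace lies in $\Lambda^0_\Q$, and its reduction is the supertrace of $\tau_0$.

By (2.1), only the fixed points of $\phi$ contribute to the latter. At such a point $\tau_0(x)=x$, because $\tau_0^k=1$ and $k$ is odd. The contribution of $x$ is therefore
$$
(-1)^{\mu(x)}=(-1)^n\operatorname{sign}\det\big(1-d\phi(x)^k\big),
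$$
where $\mu(x)$ is the index for $H^{\natural k}$; see \cite{SZ}. For odd $k$, the polynomial $1+t+\dots+t^{k-1}$ is positive on $\R$. Hence this sign equals $(-1)^n\operatorname{sign}\det(1-d\phi(x))=(-1)^n\ind(\phi,x)$.
\end{proof}

We will use the following standard properties of the mean index \cite{SZ,GG1}. The functions $\Delta_k$ and $\widetilde\AA_k$ are constant along the orbits of $\phi$. They depend continuously on the Hamiltonian and the periodic point. On $\Fix(\phi)$ they equal $k\Delta_1$ and $k\widetilde\AA_1$. At a nondegenerate point of $\Fix(\phi^k)$ we have
$$
|\mu-\Delta_k|<n,\leqno(6.1)
$$
and $\mu=\Delta_k$ if the point is hyperbolic.

\begin{proof}[Proof of Theorem III]
Suppose that no point of $\Fix(\phi^k)$ has its mean index in $[j-n,j+n]$. By compactness, the same holds for every $H'$ close to $H$. Choose such an $H'$ with $(\phi')^k$ nondegenerate.

Since $c_1|_{\pi_2(M)}=0$, the complex $CF((H')^{\natural k})$ is $\Z$-graded by $\mu$, and its homology over $\Lambda_\Q$ lies in the degrees $-n,\dots,n$. By (6.1) it has no generator of degree $j$. The set $X$ of generators of degree greater than $j$ therefore spans a direct summand, which is $\tau$-invariant. This summand is acyclic, because $j-n\in kI\subset(0,\infty)$.

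We now identify the fixed points of $\phi'$ in $X$. Since $k$ is prime to $Q$, their loops are contractible, so each is close to a point $x\in\Fix(\phi)$. The number $k\Delta_1(x)$ lies outside $kI$, and so at distance greater than $n$ from $j$. By (6.1), a fixed point of $\phi'$ near $x$ belongs to $X$ exactly when $\Delta_1(x)\geq\sup I$.

By the invariance of the fixed point index under perturbation, the sum in Lemma 6.1 equals $\chi(I)$. Thus $\chi(I)=0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem IV]
Put $\lambda=1/(n+1)$. Suppose that $[t-1,t+1]\subset kI$ contains no value of $\widetilde\AA_k$. As before, choose $H'$ close to $H$ with the same property and with $(\phi')^k$ nondegenerate. Write $G=(H')^{\natural k}$.

Let $C$ be the $\Z$-graded Floer complex of $G$ over $\Q$, generated by the capped orbits. It gives $CF(G)\otimes\Lambda_\Q$ by extension of scalars. The function
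$$
v=\AA_G-\frac\lambda2\,\mu
$$
does not depend on the capping. By (6.1), it differs from the augmented action by less than $n\lambda/2<1/2$. Hence
$$
\text{no generator has }v\in[t-\tfrac12,\,t+\tfrac12].\leqno(6.2)
$$
Let $C_-$ be the span of the generators with $v<t$. The differential raises $v$ by at most $\lambda/2$, and $\tau$ does not raise it. By (6.2), $C_-$ is a $\tau$-invariant subcomplex.
\smallskip

\n{\it Step 1: $H(C_-)\to H(C)$ is injective.}
Let a homogeneous cycle in $C_-$ be a boundary in $C$. By (2.2), it has a homogeneous primitive whose action level is higher by at most $n\lambda$. Each generator of this primitive has $v<t-\frac12+n\lambda<t+\frac12$. By (6.2), the primitive lies in $C_-$.
\smallskip

\n{\it Step 2: $H(C_-)\to H(C)$ is zero or onto.}
The homology $H(C)$ has a basis consisting of the classes $h^i$, $i\in\Z$, of degree $n-2i$, where $h$ is the hyperplane class. Put
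$$
r_i=\rho(G;h^i)-\frac\lambda2(n-2i).
$$
By nondegenerate spectrality \cite[Theorem II]{Oh}, each $r_i$ is a value of $v$. The class $h^i$ comes from $C_-$ exactly when $r_i<t$.

Recapping by a line gives $r_{i+n+1}=r_i$. The triangle inequality gives $\rho(G;h^{i+1})\leq\rho(G;h^i)$, that is, $r_{i+1}\leq r_i+\lambda$. So any two of the $r_i$ differ by at most $n\lambda<1$. By (6.2), they all lie on the same side of $t$.
\smallskip

\n{\it Step 3: Conclusion.}
By Steps 1 and 2, either $C_-$ or $C/C_-$ is acyclic. As in the preceding proof, the fixed points of $\phi'$ that generate $C/C_-$ have total index $\chi(I)$. Those that generate $C_-$ have total index $n+1-\chi(I)$, by the Lefschetz formula. Lemma 6.1 shows that one of these two numbers vanishes, contrary to the hypothesis.
\end{proof}

\section*{\bf \S 7. Applications to the growth of periodic orbits}

We now prove Theorem V. We use Chebyshev's estimate that the sum of the primes up to $T$ is at least a positive multiple of $T^2/\log T$.

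\begin{proof}[Proof of $(1)$]
Write $b=\dim H_*(M;\Q)$. By nondegeneracy, $\Fix(\phi)$ has at least $b$ elements. If $\phi$ has more than $b$ contractible periodic points, then $\Fix(\phi^m)$ has more than $b$ elements for some $m$.

All multiplicities equal $1$. Applying Theorem I to $\phi^m$, we find at least $cp$ distinct simple $p$-periodic orbits of $\phi^m$ for each prime $p\geq p_0$. Each of them lies in an orbit of $\phi$ of period at most $mp$, and an orbit of $\phi$ contains at most $m$ orbits of $\phi^m$. Therefore
$$
m\,P(T)\geq\sum_{p_0\leq p\leq T/m}c\,p ,
$$
which implies (1.3).
\end{proof}

\begin{proof}[Proof of $(2)$]
We apply Theorem III or IV to a maximal family of disjoint intervals in $kI$. This gives constants $c,C>0$ such that, for each $k$ prime to $Q$, the set $\Fix(\phi^k)$ contains at least $ck-C$ orbits with distinct values of $\Delta_k$, or of $\widetilde\AA_k$, in $kI$.

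None of these orbits is a fixed point, because $I$ is a gap. When $k$ is prime, they are therefore all simple. This proves the first assertion and (1.3).

For (1.4) we may assume that $P(T)$ is finite for all $T$. We count the pairs consisting of an integer $k\leq T$ and an orbit whose period divides $k$. The integers prime to $Q$ have positive density, so there is $c'>0$ with
$$
\sum_{1\leq m\leq T}P(T/m)\geq c'\,T^2
$$
for all large $T$. Suppose that $P(t)\leq\varepsilon t^2$ for all $t\geq t_0$. Then the left side is at most $\varepsilon\frac{\pi^2}6T^2+P(t_0)\,T$. Hence $\varepsilon\geq6c'/\pi^2$, and (1.4) follows.
\end{proof}

\begin{proof}[Proof of $(3)$]
Under a $C^2$-small perturbation of $H$, a slightly shortened gap remains a gap, and the number $\chi(I)$ does not change. This proves openness.

For density, first let $c_1|_{\pi_2(M)}=0$. After a small perturbation, $\phi$ is nondegenerate and $d\phi$ has simple eigenvalues at each fixed point. A simple eigenvalue on the unit circle can be moved along the circle by a perturbation supported near the orbit, and this changes the mean index. So we may assume that {\it no non-hyperbolic point of $\Fix(\phi)$ has the same mean index as another point of $\Fix(\phi)$}.

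Since Floer homology does not vanish in degree $n$, there is $x\in\Fix(\phi)$ with $\mu(x)=n$. By (6.1), $s=\Delta_1(x)$ is positive. The set $\{\Delta_1=s\}$ either consists of $x$ alone, or consists of hyperbolic points. In the second case all its points have $\mu=s$, and hence the same fixed point index. In both cases its total index is nonzero. Thus $\chi$ takes different values on short gaps immediately below and above $s$, and one of these values is nonzero.

Now let $M=\CP^n$. We may again assume that $\phi$ is nondegenerate. Adding to $H$ a small function which is constant near each one-periodic orbit changes the actions independently, and leaves the orbits and their mean indices unchanged. So we may assume that the fixed points have distinct augmented actions. As a gap moves from $+\infty$ to $-\infty$, the number $\chi$ changes from $0$ to $n+1$ in steps of $\pm1$. It therefore takes the value $1$, which is different from $0$ and $n+1$.
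\end{proof}

\end{document}
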